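# An exact formula for the stable fragmentation norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brandenbursky and Kędra proved that the fragmentation norm on measure-preserving transformation groups of a manifold $M$ is stably unbounded if $\pi_1(M)$ has an essential quasimorphism. We compute the stable fragmentation norm of every element exactly, for diffeomorphisms in dimensions $n\ge3$ and for homeomorphisms in dimensions $n\geq 3$, $n\ne4$. In particular, their condition is also necessary. Along the way we show that $\mathrm{Diff}_0(M)$ is bounded and uniformly perfect for every closed 4-manifold.

## 1. Introduction

### Setting

Let $M$ be a connected smooth $n$-manifold without boundary, $\mu$ a smooth positive density, and $\pi=\pi_1(M)$. All transformations and isotopies are compactly supported. We keep the standing assumption of [BK]: orbits of loops in $\mathrm{Homeo}_0(M,\mu)$ are null-homotopic. This is automatic if $M$ is noncompact or $\pi$ has trivial centre. Lifting an isotopy then gives each $f\in \mathrm{Homeo}_0(M,\mu)$ a preferred lift $\tilde f$ to the universal cover.

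Choose a Borel section $s:M\to\tilde M$ sending compact sets to relatively compact sets. Define $\gamma(f,x)\in\pi$ by $\tilde f(s(x))=\gamma(f,x)\,s(fx)$. For each $f$ this function takes finitely many values, and $\gamma(fg,x)=\gamma(g,x)\gamma(f,gx)$. The flux, or mass flow, is the homomorphism
$$\mathrm{Flux}(f)=\int[\gamma(f,x)]\,d\mu\in H_1(M;\mathbb R).$$
Let $G^0$ and $G^\infty$ be its kernels in $\mathrm{Homeo}_0(M,\mu)$ and $\mathrm{Diff}_0(M,\mu)$. For $n\ge3$ these are the groups of [BK]: by Thurston's theorem, the kernel of the flux of a volume form is the commutator subgroup [Ban].

The *fragmentation norm* $\|f\|_a$ is the least number of factors in an expression of $f$ as a product of elements of the group, each supported in a ball of measure at most $a$. A ball is an open set diffeomorphic to $\mathbb R^n$ (homeomorphic, in the case of $G^0$). The norm is independent of $a$ once $a\ge\mu(M)$, so we take $a$ finite with $0<a\le\mu(M)$.

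Let $\mathcal Q$ be the set of homogeneous quasimorphisms $\psi:\pi\to\mathbb R$ of defect at most $1$. Following Gambaudo–Ghys and Polterovich [P], put
$$\Psi(f)=\int\psi(\gamma(f,x))\,d\mu,\qquad \overline\Psi(f)=\lim_{k\to\infty}\frac{\Psi(f^k)}k .$$
Finally, put
$$S(f)=\sup_{\psi\in\mathcal Q}|\overline\Psi(f)|.$$

### Previous results

Brandenbursky and Kędra [BK] proved that $S(f)\le3\|f\|_1$. They deduced that the norm is stably unbounded if $\pi$ has an *essential* quasimorphism, meaning a homogeneous one that is not a homomorphism. The compact smooth case is due to Polterovich [P].

Later work extends the construction to higher bounded and norm-controlled cohomology [BM, Ki], and gives further lower bounds for Hamiltonian groups [KO]. To my knowledge, neither a converse nor a matching upper bound was known.

Without an invariant measure, Burago–Ivanov–Polterovich [BIP] and Tsuboi [T1, T2] proved that $\mathrm{Diff}_0(M)$ is bounded and uniformly perfect for closed $M$ of dimension $n\neq2,4$. Fukui–Rybicki–Yagasaki [FRY] treat manifolds with boundary and open manifolds. In even dimensions their general bounds depend on a triangulation, and in dimension four they require a handle decomposition without 2-handles.

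### New results

**Theorem A.** *Let $n\ge3$. Let $G=G^\infty$, or let $G=G^0$ and $n\ne4$. For every $f\in G$,*
$$\lim_{k\to\infty}\frac{\|f^k\|_a}{k}=\frac{S(f)}a .$$
*More precisely, if $f\in G^\infty$ is the end of a volume-preserving isotopy supported in an open set $U$, then*
$$S(f)\le a\|f\|_a\le S(f)+C_n\,(a+\mu(U)),\tag{1}$$
*where $C_n$ depends only on $n$. If $G=G^0$ and $M$ is closed, then $a\|f\|_a-S(f)$ is bounded on $G$.*

**Corollary B.** *For $G$ as in Theorem A, the fragmentation norm is stably unbounded if and only if $\pi$ has an essential quasimorphism. If $M$ is closed and $\pi$ has none, the norm is bounded. In that case the diameter of $G^\infty$ lies between $\mu(M)/a$ and $2C_n\mu(M)/a$.*

**Corollary C.** *Let $M$ be closed and $G$ as in Theorem A. Every homogeneous quasimorphism on $G$ that vanishes on all elements supported in balls is a multiple of $\overline\Psi$ for some $\psi\in\mathcal Q$.*

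The proof needs the following theorem, which involves no measure and no standing assumption.

**Theorem D.** *For each $n\ge3$ there is $L_n$ such that, for every connected $n$-manifold $M$, every element of $\mathrm{Diff}_c(M)_0$ is a product of $L_n$ diffeomorphisms, each isotopic to the identity within a ball. In particular, $\mathrm{Diff}_c(M)_0$ is uniformly perfect and all its conjugation-invariant norms are bounded, including when $n=4$.*

For homeomorphisms in dimension four we prove only the lower bound in (1). We make no claim about Hamiltonian groups. The formula fails for the 2-disc, where $S=0$ but the norm is stably unbounded for small $a$ [EPP].

The idea of the upper bound is that, at bounded cost, almost all the mass can be concentrated near a finite invariant set. The motion of that set is a word problem in a wreath product, whose solution is governed by commutator length in $\pi$. The remaining motion carries almost no mass and has bounded norm.

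## 2. Conventions and standard facts

From now on $n\ge3$, and $C$ denotes constants depending only on $n$. For open $U\subset M$, let $H(U)$ be the group of ends of smooth isotopies compactly supported in $U$. Let $H(U,\nu)$ be the subgroup preserving a density $\nu$.

A smooth positive density $\nu$ is *admissible* if $\nu-\mu$ has compact support and integral zero. Let $|f|_{a,\nu}$ be the word length, possibly infinite, with respect to the union of the groups $H(B,\nu)$ over balls with $\nu(B)\le a$. Write $|f|_a=|f|_{a,\mu}$. Then $\|f\|_a\le|f|_a$, and
$$|efe^{-1}|_{a,e_*\nu}=|f|_{a,\nu}$$
for every diffeomorphism $e$.

**Moser's theorem [Mo].** If $U$ is connected and $\nu-\nu'$ is compactly supported in $U$ with integral zero, then some element of $H(U)$ takes $\nu$ to $\nu'$. It is generated by vector fields dual to a compactly supported primitive of $\nu-\nu'$. (Forms are twisted by the orientation bundle when necessary.) There are two standard consequences.

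* Elements of $H(U,\nu)$ are ends of $\nu$-preserving isotopies in $U$.
* Finitely many volume- and orientation-preserving germs in a ball $B$, with distinct sources and distinct targets, are realized by an element of $H(B,\mu)$. Realize them in $H(B)$ and apply Moser's theorem away from the points.

**Merging balls.** If $B_i$ are finitely many disjoint balls of total measure at most $a$, each element of $\prod H(B_i)$ lies in $H(B)$ for one ball of measure at most $a$. To see this, shrink the balls and join them by thin tubes.

The handles of a fine triangulation show that any compact set is covered by $n+1$ finite families, each consisting of disjoint, arbitrarily small balls. In a connected manifold it is therefore covered by $n+1$ balls.

**Flux and quasimorphisms.** Changing the section changes $\gamma$ by a finite-valued coboundary. So $\mathrm{Flux}$ and $\overline\Psi$ do not depend on the section, and both vanish on elements supported in balls. On ends of isotopies supported in $U$, the cocycle identity shows that $\Psi$ has defect at most $\mu(U)$. Hence, on this group,
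$$|\overline\Psi-\Psi|\le\mu(U),\qquad |\overline\Psi(fg)-\overline\Psi(f)-\overline\Psi(g)|\le4\mu(U).\tag{2}$$

For a connected noncompact open set $U$, we write $\gamma_U$ and $\mathrm{Flux}_U$ for the cocycle and flux of the manifold $U$. The map $\mathrm{Flux}_U$ is onto, by flows along embedded circles. When $H_1(U;\mathbb R)$ is finite-dimensional, products of such flows give a continuous section.

**Handles.** A connected manifold $U$ has *index $\le k$* if it is the interior of a compact manifold built from handles of index at most $k$. We use two facts.

* If $k\ge2$, the open cocores of the $k$-handles form a properly embedded submanifold $Q$, a finite union of copies of $\mathbb R^{n-k}$. Its complement has index $\le k-1$. The same holds for a disjoint parallel copy of $Q$.
* If $k<n$, then $U$ has a *spine* $R$. This is a compact connected finite union of submanifolds of dimension at most $k$, such that $H(U)$ moves any compact set into any neighbourhood of $R$. It is obtained from a gradient flow.

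An *open handlebody* is a manifold $V$ of index $\le1$. A *core* $K\subset V$ is the compact complement of an open collar of its end. Since $\partial K$ is connected, $M\setminus K$ is connected whenever $V\subset M$.

## 3. Wreath products and the lower bound

Let $X$ be a set with $m$ elements. Let $W=\pi\wr \mathrm{Sym}(X)$ be the group of $\pi$-equivariant permutations of $\pi\times X$. Write $w(1,x)=(\gamma(w,x),wx)$, and call the $\gamma(w,x)$ the *labels* of $w$.

The *holonomy* of a cycle of $w$ is the conjugacy class of the ordered product of its labels. Cycle lengths and holonomies determine $w$ up to conjugacy. Elements with trivial labels are called permutations.

Call $w$ *$p$-flat* if it is conjugate in $W$ to a permutation moving at most $p$ points. Let $\ell_p$ be the word length in $p$-flat elements.

**Lemma 1.** *If $w$ is a product of elements $w_i$, where $w_i$ is $p_i$-flat, then $\big|\sum_x\psi(\gamma(w,x))\big|\le m+\sum p_i$ for all $\psi\in\mathcal Q$.*

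*Proof.* Let $\Theta(w)$ be the sum of $\psi$ over the holonomies of the cycles of $w$. It is conjugation invariant, and differs from $\sum_x\psi(\gamma(w,x))$ by at most $m$.

Multiplication by a transposition merges two cycles with holonomies $u,v$ into one with holonomy $uv$, or does the reverse. So multiplication by a conjugate of a transposition changes $\Theta$ by at most $1$. A $p$-flat element is a product of at most $p$ such conjugates. ∎

**Lemma 2.** *Let $2\le p\le m$. Suppose that the product of the labels of $w$, in some order, is $\gamma\in[\pi,\pi]$. Then*
$$\ell_p(w)\le\frac{2\,\mathrm{cl}(\gamma)}{p-1}+\frac{15m}p,$$
*where $\mathrm{cl}$ is commutator length in $\pi$.*

*Proof.* Every permutation has $\ell_p\le\lceil m/\lfloor p/2\rfloor\rceil\le4m/p$, since one factor can put $\lfloor p/2\rfloor$ points in place.

Let $e\in W$ fix $X$ and have one label equal to $\gamma$, the others being trivial. Left multiplication by a permutation preserves labels, and can turn $w$ into an $m$-cycle with holonomy $\gamma$. That element is conjugate to a permutation times $e$. Thus $\ell_p(w)\le\ell_p(e)+8m/p$.

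Put $j=\lceil2\,\mathrm{cl}(\gamma)/(p-1)\rceil+2$. Let $\Sigma$ be a $p$-fold cyclic cover of a disc, totally branched over $j$ points. It is connected, has $\chi=p-j(p-1)$, and has at most $p$ boundary circles. Its genus is therefore at least $(j-2)(p-1)/2\ge \mathrm{cl}(\gamma)$.

So there is a principal $\pi$-bundle over $\Sigma$ with holonomy $\gamma$ on one boundary circle and trivial holonomy on the others. View its total space as a branched cover of the disc, and identify a regular fibre with $p$ of the orbits in $\pi\times X$.

The monodromy around each branch point is a $p$-cycle with trivial holonomy, so it is $p$-flat. The product of these $j$ elements is the boundary monodromy, which is conjugate to a permutation times $e$. Hence $\ell_p(e)\le j+4m/p$, and the lemma follows. ∎

**Proposition 3.** *For $f\in G^0$ or $f\in G^\infty$ we have $S(f)\le a\|f\|_a$.*

*Proof.* Write $f=g_k\cdots g_1$, where $Y_i=\operatorname{supp}g_i$ lies in a ball of measure at most $a$. Put $Y=\bigcup Y_i$. Each $g_i$ is isotopic to the identity through measure-preserving homeomorphisms of its ball [F, Proposition 3.8]. Comparing $s$ with a continuous section over that ball gives
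$$\gamma(g_i,x)=u_i(x)\,u_i(g_ix)^{-1}$$
for a finite-valued Borel function $u_i:Y\to\pi$.

Partition $Y$ into finitely many Borel cells on which all $u_i$ and $1_{Y_i}$ are constant. The *itinerary* $\omega=(\omega_0,\dots,\omega_k)$ of a point $x$ lists the cells containing $x,\ g_1x,\ g_2g_1x,\dots$. Let $v_\omega$ be the measure of the set of points with itinerary $\omega$, and discard itineraries of measure zero.

For each cell $P$, the sum $\sum_{\omega_i=P}v_\omega$ is independent of $i$. These are rational linear equations. So they have positive rational solutions $n_\omega/d$ arbitrarily close to $(v_\omega)$.

Let $X$ consist of $n_\omega$ particles of each itinerary $\omega$, and colour each particle by $\omega_0$. The equations allow us to choose bijections $\beta_i:X\to X$, with $\beta_0=\mathrm{id}$, such that for a particle $x$ of itinerary $\omega$:

* $\beta_i(x)$ has colour $\omega_i$;
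* $\beta_i(x)=\beta_{i-1}(x)$ whenever $\omega_{i-1}\not\subset Y_i$.

Then $\sigma_i=\beta_i\beta_{i-1}^{-1}$ moves only points whose colour lies in $Y_i$. Give it the labels $u_i(x)u_i(\sigma_ix)^{-1}$, evaluating $u_i$ on colours. The resulting element $w_i\in W$ is conjugate to $\sigma_i$. The label of $w_k\cdots w_1$ at a particle is the value of $\gamma(f,\cdot)$ on its itinerary.

Apply Lemma 1, divide by $d$, and pass to the limit. This gives $|\Psi(f)|\le\mu(Y)+ka$. The same argument gives $|\Psi(f^j)|\le\mu(Y)+jka$ for all $j$, so $|\overline\Psi(f)|\le ka$. ∎

## 4. Proof of Theorem D

The first two lemmas include volume-preserving versions for later use.

**Lemma 4 (cutting).** *Let $Q$ be a properly embedded submanifold of a connected manifold $U$, with tubular neighbourhood $A$. Let $h$ be the end of an isotopy $h_t$ of $U$ with $h_t(Q)\subset A$ for all $t$. Then $h=gv$ with $g\in H(A)$ and $v\in H(U\setminus Q)$.*

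*If $h$ preserves $\mu$, then $g$ and $v$ can be chosen to preserve $\mu$ in either of the following cases:*

1. *$Q$ has codimension at least $2$;*
2. *$Q$ is a two-sided hypersurface, $U$ is noncompact of finite measure, and $\mathrm{Flux}_Uh=0$.*

*Proof.* Isotopy extension gives an isotopy $g_t$ in $A$ that equals $h_t$ near $Q$. Put $g=g_1$ and $v=g^{-1}h$.

If $h$ preserves $\mu$, then $g^*\mu-\mu$ is compactly supported in $A\setminus Q$. It has integral zero on each component $A_i$ of $A$. It suffices to show that it has integral zero on each component of $A\setminus Q$. Moser's theorem then gives $k\in H(A\setminus Q)$ such that $gk$ and $k^{-1}v$ preserve $\mu$.

In case 1, each $A_i\setminus Q$ is connected, and we are done.

In case 2, let $A_i^+$ be one side of $Q_i=Q\cap A_i$. The pairing of $\mathrm{Flux}_Uh$ with $Q_i$ is the integral of the algebraic number of crossings of $Q_i$ by a trajectory. Follow the isotopy of $v$ and then that of $g$. For the trajectory of $x$, the number of crossings is $1_{A_i^+}(hx)-1_{A_i^+}(g^{-1}hx)$. Its integral is $\mu(A_i^+)-\mu(gA_i^+)$, which must therefore vanish. ∎

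The next lemma is a version of the displacement trick of [BIP, T1].

**Lemma 5 (displacement).** *Let $R\subset M$ be a compact connected finite union of submanifolds of dimension less than $n/2$. Given $L$ and $a$, there is a connected open set $O\supset R$ with the following property. If $h_i\in H(B_i)$ for balls $B_1,\dots,B_L\subset O$, then $h_1\cdots h_L$ is a product of $4n+5$ elements of groups $H(B)$ with $\mu(B)\le a$. These elements preserve $\mu$ if the $h_i$ do.*

*Proof.* We use general position in the following form. Suppose that finitely many divergence-free fields span the tangent spaces of $M$ along $R$. By Sard's theorem, the composition of their flows for generic small times moves $R$ off any given finite union of submanifolds of dimension less than $n/2$.

Cover $R$ by $n+1$ balls inside a connected neighbourhood of measure at most $a$. Using fields supported in these balls, we obtain $\theta_0$ with $|\theta_0|_a\le n+1$ that displaces a neighbourhood $O_0$ of $R$.

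Next we find $F\in H(O_0,\mu)$ such that $R,FR,\dots,F^LR$ are pairwise disjoint. Suppose inductively that $R,\dots,F^jR$ are pairwise disjoint. Choose $\eta\in H(O_0,\mu)$, supported away from $R,\dots,F^{j-1}R$, that moves $F^jR$ off $F^{-1}R$. Replacing $F$ by $F\eta$ completes the inductive step.

The commutator $\theta=F\theta_0F^{-1}\theta_0^{-1}$ equals $F$ on $O_0$, and $|\theta|_a\le2n+2$. Choose $O$ so small that $O,\theta O,\dots,\theta^LO$ are pairwise disjoint and $L\mu(O)\le a$. For $q=\prod_{i=0}^{L-1}\theta^i(h_{i+1}\cdots h_L)\theta^{-i}$ one checks on each $\theta^iO$ that
$$h_1\cdots h_L=(q\theta q^{-1}\theta^{-1})\prod_{i=1}^L\theta^ih_i\theta^{-i}.$$
The commutator needs $4n+4$ factors. The last product needs one, by merging balls. ∎

For a connected manifold $U$, let $\mathcal B$ be the union of the groups $H(B)$ over balls $B\subset U$. For a submanifold $Q$, let $H_Q\subset H(U)$ be the group of ends of isotopies preserving $Q$ setwise.

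The next proof puts all finger moves before all Whitney moves. This device is familiar from the isotopy theory of 4-manifolds [Q].

**Lemma 6.** *Let $P,Q\subset U$ be disjoint properly embedded finite unions of copies of $\mathbb R^q$, where $2q\le n$. Then $H(U)=\mathcal B^3H_QH_P$.*

*Proof.* A coset $x=gH_P$ determines a submanifold $P_x=g(P)$. Write $x\sim y$ if $y\in H_Qx$. Multiplying by an element supported in a tubular neighbourhood of $Q$ makes $f(P)$ transverse to $Q$. It therefore suffices to prove that $f\in\mathcal B^2H_QH_P$ for such $f$.

Suppose that $g_t(P)$ is transverse to $Q$ for all $t$ along a path $g_t$. Then its normal velocity extends to a compactly supported field tangent to $Q$. The flow $u_t$ of this field satisfies $u_tg_0(P)=g_t(P)$. Hence $g_0H_P\sim g_1H_P$. If $2q\le n-2$, a generic path is of this kind, and we are done.

*Moves.* In the two remaining cases, a generic path fails to be transverse at finitely many times, in the standard way. Up to $\sim$, each such passage is a *move* $x\mapsto bx$. Here $b\in H(\operatorname{int}E)$ for a closed coordinate box $E$ of the following kind.

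* If $2q=n$, there are coordinates $(h,s,y,z)\in\mathbb R\times\mathbb R\times\mathbb R^{q-1}\times\mathbb R^{q-1}$ near $E$ in which $Q=\{h=0,\ y=0\}$. Both $P_x$ and $bP_x$ are graphs $\{h=\phi(s,y),\ z=0\}$. In a *finger move*, $\phi(\cdot,0)$ has no zero before the move and exactly two simple zeros after it. A *Whitney move* is the inverse of a finger move.
* If $2q=n-1$, omit $s$ and take $y,z\in\mathbb R^q$. In a *crossing*, $\phi(0)$ changes sign.

The *centre* of a finger move or crossing is an $h$-segment in $\{y=z=0\}$ joining $Q$ to $P_x$. The centre of a Whitney move is the Whitney disc between them in that plane.

An isotopy that preserves $P_x$ and $Q$ and is supported near $E$ shrinks $E$ into any neighbourhood of the centre. To construct it, contract $z$, then contract $y$ along the graph, and then contract the remaining rectangle or interval.

A *system* at $x$ is a finite set of moves at $x$ with disjoint boxes. We identify it with the product of its members, which lies in $\mathcal B$.

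*Claim.* Let $\mathcal S$ be a system and $b$ a move at $x$. Suppose that the centre of $b$ is an arc, or that all centres in $\mathcal S$ are arcs. Then their boxes can be made disjoint by conjugating either $b$ or $\mathcal S$ by the end of an isotopy preserving $P_x$ and $Q$. This changes $bx$ and $\mathcal Sx$ only up to $\sim$.

By shrinking, it suffices to separate the centres by such an isotopy. First move the endpoints of the arcs within $P_x$ and $Q$. They must avoid finitely many points, or finitely many arcs in the case $2q=n$, where $q\ge2$. Then move the interiors of the arcs in the complement of $P_x\cup Q$. They can avoid other arcs because $n\ge3$. They can avoid Whitney discs because these occur only when $n\ge4$. The last assertion holds because the conjugating map lies in $H_Q$ and fixes the coset $x$. This proves the claim.

*Induction.* Let $x$ be obtained from $x_0=H_P$ by finitely many moves and equivalences. We show that there are a coset $y$ and systems $\mathcal S^-,\mathcal S^+$ at $y$, containing no finger moves, such that
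$$\mathcal S^-y\sim x_0,\qquad \mathcal S^+y\sim x.$$
For $x=x_0$, take $y=x_0$ and empty systems.

Suppose the statement holds for $x$, and let $b$ be a move at $x$. Transporting $y$ and both systems by an element of $H_Q$, we may assume that $\mathcal S^+y=x$. The inverses of the members of $\mathcal S^+$ form a system at $x$ whose centres are arcs. By the claim, we may assume that the box of $b$ is disjoint from theirs. Then $b$ is also a move at $y$.

If $b$ is not a finger move, add it to $\mathcal S^+$. If $b$ is a finger move, use the claim at $y$ to make the boxes of $\mathcal S^-$ disjoint from that of $b$. Then replace $y$ by $by$, and add the Whitney move $b^{-1}$ to $\mathcal S^-$. In both cases the statement holds for $bx$.

Taking $x=fH_P$ gives $f\in\mathcal S^+(\mathcal S^-)^{-1}H_QH_P$, after the same normalization $\mathcal S^+y=x$. ∎

**Proof of Theorem D.** Every isotopy is supported in the interior $U$ of a compact connected manifold. We bound the $\mathcal B$-length on $H(U)$, for $U$ of index $\le k$, by induction on $k$.

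Suppose that $2k<n$. By ordinary fragmentation [Ban], write $f$ as a product of some number $L$ of elements of $\mathcal B$. Apply Lemma 5 to a spine of $U$, using any density, and conjugate all $L$ factors into $O$. This gives the bound $4n+5$.

Suppose that $2k\ge n$. Apply Lemma 6 to the cocores $Q$ of the $k$-handles and a parallel copy $P$. By Lemma 4, $H_Q\subset\mathcal B\,H(U\setminus Q)$, and likewise for $P$. So a bound $L$ for index $\le k-1$ gives the bound $2L+5$ for index $\le k$.

Finally, $H(\mathbb R^n)$ is bounded and each of its elements is a product of two commutators [BIP, T1]. Every element of $\mathcal B$ is conjugate into $H(B_0)$ for a fixed ball $B_0$. This gives the last assertion. ∎

## 5. Volume-preserving lemmas

**Lemma 7 (reduction to a handlebody).** *Let $U$ be the interior of a compact connected manifold with nonempty boundary. Let $f\in H(U,\mu)$ have $\mathrm{Flux}_Uf=0$. Then $f=b_1\cdots b_Cf_1$, where:*

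* *$b_i\in H(B_i,\mu)$ for balls $B_i\subset U$;*
* *$f_1\in H(V,\mu)$ for an open handlebody $V\subset U$ of full measure, and $\mathrm{Flux}_Vf_1=0$.*

*Proof.* Let $U$ have index $\le k$ with $k\ge2$, and let $Q$ be the cocores of the $k$-handles. It suffices to pass from $U$ to $U\setminus Q$ using $L_n+1$ factors.

By Theorem D, $f=g_{L_n}\cdots g_1$ with $g_i\in H(B_i)$. Write $g_i^*\mu-\mu=d\omega$, with $\omega$ compactly supported in $B_i$. Put $Q_i=g_{i-1}\cdots g_1(Q)$.

The $(n-1)$-form $\omega$ pulls back to zero on $Q_i$, for reasons of dimension. So locally $\omega=\sum dy_j\wedge\alpha_j$, where the $y_j$ are coordinates normal to $Q_i$. Patch the forms $\sum y_j\alpha_j$ by a partition of unity. We obtain a form $\beta$, compactly supported in $B_i$, with $d\beta=\omega$ at every point of $Q_i$.

Moser's isotopy for the primitive $\omega-d\beta$ fixes $Q_i$ pointwise. Its end $k_i$ satisfies $g_ik_i\in H(B_i,\mu)$. Put $b=(g_{L_n}k_{L_n})\cdots(g_1k_1)$. Then $b^{-1}f$ is isotopic to the identity through maps fixing $Q$. Lemma 4 gives $b^{-1}f=gv$ with $g\in H(A,\mu)$ and $v\in H(U\setminus Q,\mu)$. Here $A$ is a disjoint union of balls, so $g$ counts as one factor.

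The flux of $v$ in $U\setminus Q$ vanishes in $H_1(U;\mathbb R)$. By Mayer–Vietoris, it comes from $H_1(A\setminus Q;\mathbb R)$. Transferring a suitable element of $H(A\setminus Q,\mu)$ from $v$ to $g$ makes it zero. ∎

Fix a Riemannian metric. An isotopy is *$\epsilon$-small* if it keeps every point at distance less than $\epsilon$ from its starting position.

**Lemma 8 (small isotopies).** *Let $V$ be an open handlebody of finite measure, and let $Z\subset V$ be compact. There is $\epsilon>0$ with the following property. Suppose that $h\in H(V,\mu)$ has $\mathrm{Flux}_Vh=0$ and is the end of an $\epsilon$-small isotopy supported in $Z$. The isotopy need not preserve $\mu$. Then $|h|_a\le\mu(V)/a+2$, using balls in $V$.*

*Proof.* Choose a decomposition into 0-handles and 1-handles with $j=\lceil\mu(V)/a\rceil$ handles of index $0$. The cocores $Q$ of the 1-handles cut $V$ into $j$ balls. Some admissible density on $V$ gives these balls equal measure. Transporting $Q$ by Moser's theorem, we may assume that each has $\mu$-measure at most $a$.

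Choose a tubular neighbourhood $A$ of $Q$ with $\mu(A)\le a$. For small $\epsilon$ the isotopy keeps $Q$ in $A$. Case 2 of Lemma 4 then gives $|h|_a\le j+1$. ∎

In particular, every $h\in H(V,\mu)$ with $\mathrm{Flux}_Vh=0$ is a finite product of elements of groups $H(B,\mu)$ with $B\subset V$. Indeed, use the section of the flux to correct a volume-preserving isotopy so that its flux is zero at all times, and then subdivide time.

**Lemma 9 (small mass).** *Let $U\subset M$ be open, connected and noncompact. Let $r\in H(U,\mu)$ have $\mathrm{Flux}_Ur=0$. There are a compact set $Z\subset U$ and $\delta_0>0$ such that $|r|_{a,\nu}\le C$ whenever $\nu$ is admissible and $\nu=\delta\mu$ near $Z$ for a constant $0<\delta<\delta_0$.*

*Proof.* Homology has compact supports, so we may assume that $U$ is the interior of a compact submanifold. By Lemma 7 and the preceding remark,
$$r=b_1\cdots b_C\,h_1\cdots h_L .$$
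Every factor lies in some $H(B,\mu)$, and the balls of the $h_i$ lie in a core $K$ of an open handlebody $V$. The number $L$ is not controlled.

Shrink the balls of the $b_i$ to be relatively compact in $U$. Let $Z$ contain these balls and $K$. All factors then preserve $\nu$, and $|b_i|_{a,\nu}\le1$ for small $\delta$.

Apply Lemma 5 in $M$ to a spine of $V$ and to this $L$, obtaining $O$. Choose $\phi\in H(V)$ with $\phi(K)\subset O$. If $\delta\mu(K)<\mu(\phi K)$, there is an admissible density $\lambda$ that equals $\phi_*\nu$ near $\phi K$ and equals $\mu$ outside a compact subset of $O$.

Moser's theorem in the connected set $M\setminus\phi K$ takes $\phi_*\nu$ to $\lambda$. Moser's theorem in $O$ takes $\lambda$ to $\mu$. Composing, we obtain $e$ with $e_*\nu=\mu$ and $e(K)\subset O$. By Lemma 5,
$$|h_1\cdots h_L|_{a,\nu}=|e\,h_1\cdots h_L\,e^{-1}|_a\le4n+5 .\qquad∎$$

**Lemma 10 (small transport).** *Let $Z$ be a compact subset of a connected open set $O$, and let $\epsilon>0$. There are finitely many functions $\phi_j\in C_c^\infty(O)$ and $\eta>0$ with the following property. Suppose that $\nu$ is admissible, $\nu-\mu$ is supported in $Z$, and $\big|\int\phi_j(\nu-\mu)\big|<\eta$ for all $j$. Then $t_*\nu=\mu$ for the end $t$ of an $\epsilon$-small isotopy in $O$.*

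*Proof.* Cover $Z$ by balls $B_j\subset O$ of diameter less than $\epsilon/(n+2)$, forming $n+1$ families of disjoint balls. Choose $\phi_j\ge0$ supported in $B_j$, with $\sum\phi_j=1$ on $Z$.

Consider the linear map $\beta\mapsto(\int\phi_j\beta)_j$ on smooth signed densities supported in $Z$ with integral zero. Fix a linear right inverse on its image. It produces $\beta$, in a fixed finite-dimensional space and of size $O(\eta)$, such that $\mu'=\mu+\beta$ satisfies
$$\int\phi_j(\nu-\mu')=0\quad\text{for all }j.$$
For small $\eta$, the density $\mu'$ is positive, and Moser's isotopy from $\mu'$ to $\mu$ is $\epsilon/(n+2)$-small.

Now pass from $\nu$ to $\mu'$ by subtracting the terms $\phi_j(\nu-\mu')$, one family at a time. The intermediate densities are pointwise convex combinations of $\nu$ and $\mu'$, so they are positive. Each of the $n+1$ steps is realized by Moser isotopies in disjoint balls $B_j$. ∎

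Let $X\subset M$ be finite, and fix a volume-preserving chart centred at each of its points. Call a diffeomorphism *rigid* if it permutes $X$ and, in these charts, is an orthogonal map near each point of $X$. Preferred lifts define a homomorphism from the rigid elements of $H(M,\mu)$ to $W=\pi\wr\mathrm{Sym}(X)$.

**Lemma 11.**

1. *Every $p$-flat element of $W$ is induced by a rigid element of $H(B,\mu)$, where $B$ is a relatively compact ball whose closure contains at most $p$ points of $X$.*
2. *A rigid element inducing $1\in W$ has the form $zr$, where $r\in H(M\setminus X,\mu)$ and $z\in\prod_{x\in X}H(B_x,\mu)$ is rigid. Here the $B_x\ni x$ are small balls with disjoint closures.*

*Proof.* (1) The element permutes at most $p$ points of $\tilde M$ with distinct projections, and fixes all other fibres over $X$. Since $n\ge3$, there is an embedded arc in $M$ that avoids the rest of $X$ and has a lift through these points. Let $B$ be a thin neighbourhood of the arc. Realize the permutation, with rigid germs, in $H(B,\mu)$.

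(2) The ordered configuration space of $|X|$ points in $M$ has fundamental group $\pi^X$, because the diagonals have codimension at least $3$. By isotopy extension, the given element is therefore isotopic to the identity through maps fixing $X$.

The derivatives at $x\in X$ form a path that is homotopic, relative to its endpoints, to a path $A_x(t)$ in $SO(n)$. In the chart at $x$, put $z(y)=A_x(\beta(|y|))y$, where $\beta$ is a cutoff equal to $1$ near $0$. This map preserves $\mu$.

After composing with $z^{-1}$, the map is the identity near $X$, and its loop of frames at $X$ is null-homotopic. So it is isotopic to the identity relative to a neighbourhood of $X$. ∎

## 6. The upper bound

We use Bavard duality [Bav]. For $\gamma\in[\pi,\pi]$, it states that
$$2\,\mathrm{scl}(\gamma):=2\lim_{k\to\infty}\frac{\mathrm{cl}(\gamma^k)}k=\sup_{\psi\in\mathcal Q}|\psi(\gamma)|.$$

**Proposition 12.** *Let $M$ be noncompact, and let $V\subset M$ be an open handlebody with $a<\mu(V)<\infty$. If $f\in H(V,\mu)$ and $\mathrm{Flux}_Vf=0$, then $a|f|_a\le S(f)+C\mu(V)$.*

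*Proof.* Choose a core $K\subset V$ with $\mu(K)>a$ and $f\in H(\operatorname{int}K,\mu)$. Let $K^+$ be a larger core, and let $O$ be the interior of a still larger one. Let $\epsilon$ be given by Lemma 8 for $Z=\overline O$.

Choose $\epsilon'>0$ so that $t_uc_uft_u^{-1}f^{-1}$ is an $\epsilon$-small isotopy whenever $t_u$ and $c_u$ are $\epsilon'$-small isotopies in $O$. Let $\phi_j$ and $\eta$ be given by Lemma 10 for $K^+$, $O$ and $\epsilon'$.

**Step 1: a finite invariant set.** This step follows the idea of Lax's periodic approximation [L].

Triangulate $K$ with mesh less than $\epsilon'$, so finely that each $\phi_j$ varies by less than $\eta/(4\mu(K))$ on each simplex. Call the open $n$-simplices *cells*. Choose a section $V\to\tilde V$ that is continuous on each cell. Over $K$, use the induced section into $\tilde M$.

A *type* is a triple $\tau=(P,P',\gamma_\tau)$, with $P,P'$ cells, for which the open set
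$$\{x\in P:\ f(x)\in P',\ \gamma_V(f,x)=\gamma_\tau\}$$
is nonempty. There are finitely many types. The measures $v_\tau>0$ of these sets solve the rational linear system
$$\sum_{\tau\text{ from }P}v_\tau=\sum_{\tau\text{ to }P}v_\tau\ \text{ for every cell }P,\qquad\sum_\tau v_\tau[\gamma_\tau]=0\in H_1(V;\mathbb R).\tag{3}$$

We also write $\gamma_\tau$ for its image in $\pi$. On the solution space of (3), put
$$\mathcal N(x)=\sup_{\psi\in\mathcal Q}\Big|\sum_\tau x_\tau\psi(\gamma_\tau)\Big|.$$
For an integral solution $x$ we have $\prod\gamma_\tau^{x_\tau}\in[\pi,\pi]$, because $H_1(V;\mathbb Z)$ is torsion-free. So $\mathcal N(x)$ is finite. Integral solutions span the solution space, so $\mathcal N$ is a continuous seminorm there. By (2), $\mathcal N(v)\le S(f)+\mu(K)$.

Choose a positive integral solution $(n_\tau)$, with sum $m_0$, such that $v'_\tau=\mu(K)n_\tau/m_0$ is close enough to $v_\tau$ for the following to hold.

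* $\mathcal N(v')\le S(f)+2\mu(K)$.
* Every positive measure $\rho$ on the union of the cells that gives each cell $P$ the mass $\sum_{\tau\text{ from }P}v'_\tau$ satisfies
$$\Big|\int\phi_j\,d\rho-\int_K\phi_j\,d\mu\Big|<\eta/2\quad\text{for all }j.\tag{4}$$

Put $\gamma_0=\prod\gamma_\tau^{n_\tau}\in[\pi,\pi]$. Since $|\psi(\gamma_0)-\sum n_\tau\psi(\gamma_\tau)|\le m_0$, Bavard duality gives
$$2\,\mathrm{scl}(\gamma_0)\,\frac{\mu(K)}{m_0}\le S(f)+3\mu(K).$$

For a large integer $k$, put $m=km_0$ and $\kappa=\mu(K)/m$. Let $p$ be the largest integer with $\kappa p<a$. Then $\kappa(p-1)\to a$ as $k\to\infty$. Fix $k$ so large that $2\le p\le m$ and
$$\frac{2\,\mathrm{cl}(\gamma_0^k)}{p-1}\le\frac{S(f)+4\mu(K)}a,\qquad\frac mp\le\frac{2\mu(K)}a.\tag{5}$$

Let $X$ consist of $kn_\tau$ points of each type $\tau$. By (3), each cell contains equally many points of $X$ and of $f(X)$. Hence there is $c\in\prod_PH(P,\mu)$ such that $f'=cf$ permutes $X$ and is rigid. We have $\mathrm{Flux}_Vf'=0$, and $\gamma_V(f',x)=\gamma_V(f,x)$ for $x\in X$.

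**Step 2: factorization.** The labels of $f'$ multiply, in a suitable order, to $\gamma_0^k$. By Lemmas 2 and 11 and by (5),
$$f'=w_1\cdots w_l\,z\,r,\qquad l\le\frac{S(f)+34\mu(K)}a.$$
Here $w_i\in H(B_i,\mu)$, $z$ and $r$ are as in Lemma 11.

Since $H_1(M\setminus X;\mathbb R)=H_1(M;\mathbb R)$, the flux of $r$ in $M\setminus X$ is zero. Let $Z\subset M\setminus X$ and $\delta_0$ be given by Lemma 9 for $r$.

**Step 3: concentration of the mass.** Let $\rho$ be a sum of identical smooth radial bumps of mass $\kappa$, one in the chart at each point of $X$. Take the bumps so narrow that:

* $\rho$ is invariant under $f'$, $z$ and all the $w_i$;
* each bump lies in its cell and in $B_x$, and misses $Z$;
* $\gamma_V(f',\cdot)$ is constant on each bump;
* $\rho(B_i)\le\kappa p$ for every $i$.

Let $Z_1$ be a compact set containing $K$, $Z$ and all the balls $B_i$ and $B_x$. Let $\chi:M\to[0,1]$ be a compactly supported cutoff equal to $1$ near $Z_1$. Let $\rho_0\ge0$ be a smooth density, compactly supported outside $Z_1$, of mass $\int\chi\,d\mu-\mu(K)$. For small $\delta\in(0,\delta_0)$ put
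$$\nu=\mu+(1-\delta)(\rho+\rho_0-\chi\mu).$$

This density is admissible. It equals $\delta\mu+(1-\delta)\rho$ near $Z_1$, so every factor in Step 2 preserves it. Since $\kappa p<a$, for small $\delta$ we have $|w_i|_{a,\nu}\le1$. Merging the balls $B_x$ in groups of $p$ likewise gives $|z|_{a,\nu}\le\lceil m/p\rceil$. Lemma 9 gives $|r|_{a,\nu}\le C$. As $a<\mu(K)$, we conclude that
$$a|f'|_{a,\nu}\le S(f)+C\mu(K).\tag{6}$$

**Step 4: return to $\mu$.** Define $\nu'$ by the same formula as $\nu$, but with a cutoff $\chi'$ equal to $1$ near $K$ and a density $\rho_0'$ supported outside $K$. Take both supported in $K^+$, with $\int\chi'\,d\mu-\mu(K)$ very small.

Then $\nu'=\nu$ near $K$. By Moser's theorem in the connected set $M\setminus K$, a diffeomorphism commuting with $f'$ takes $\nu$ to $\nu'$. So $|f'|_{a,\nu'}=|f'|_{a,\nu}$.

By (4), Lemma 10 applies to $\nu'$. It gives the end $t$ of an $\epsilon'$-small isotopy in $O$ with $t_*\nu'=\mu$. Therefore $f''=tf't^{-1}$ preserves $\mu$, and $|f''|_a=|f'|_{a,\nu}$.

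The flux of $f''$ in $V$ equals the flux of $f'$ computed with $\nu'$. By (3), this is
$$\delta\,\mathrm{Flux}_Vf'+(1-\delta)\,\kappa k\sum_\tau n_\tau[\gamma_\tau]=0 .$$
Finally, $f''f^{-1}=tc\,ft^{-1}f^{-1}$ is the end of an $\epsilon$-small isotopy in $O$. Lemma 8 gives $|f''f^{-1}|_a\le\mu(V)/a+2$. Together with (6), this proves the proposition. ∎

### Proof of Theorem A for diffeomorphisms

The lower bound in (1) is Proposition 3. For the upper bound we may assume that $\mu(U)<\infty$. We may also assume that $a<\mu(M)$, since the case of equality follows by letting $a'\uparrow a$.

*Suppose that $M$ is noncompact.* There is a compact connected submanifold $N$ of codimension zero such that
$$f\in H(\operatorname{int}N,\mu),\qquad \mathrm{Flux}_{\operatorname{int}N}f=0,\qquad a<\mu(N)\le\mu(U)+2a .$$
To obtain it, start with a compact neighbourhood in $U$ of the support of the isotopy. Enlarge it if its measure is too small, and connect it by thin tubes. Then add a thin neighbourhood of a smooth 2-chain bounding the flux.

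Lemma 7 gives $f=b_1\cdots b_Cf_1$. By (2), $S(f_1)\le S(f)+C\mu(N)$. So Proposition 12 gives
$$a|f_1|_a\le S(f)+C\mu(N).$$
A ball is an open handlebody, and $S(b_i)=0$. Hence either $|b_i|_a\le1$, or Proposition 12 gives $a|b_i|_a\le C\mu(N)$. This proves (1).

*Suppose that $M$ is closed.* Removing a point changes neither $\pi$ nor the total measure. This settles the case $U\ne M$.

If $U=M$, fix a point $x$. Its trajectory is homotopic, relative to its endpoints, to a concatenation of two embedded arcs. So there are $b_i\in H(B_i,\mu)$, $i=1,2$, such that $(b_1b_2)^{-1}f$ is rigid for $X=\{x\}$ and induces $1\in W$. By Lemma 11, $f=b_1b_2zr$. Each of the four factors is the end of an isotopy in a punctured copy of $M$. The noncompact case and (2) now give (1).

Apply (1) to $f^k$ and use $S(f^k)=kS(f)$ to obtain the formula for the stable norm. ∎

### Proof of Theorem A for homeomorphisms

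We use three known results.

**(a)** For any open cover of $M$, the group $G^0$ is generated by its elements supported in members of the cover [F, §6 and Appendix A.6].

**(b)** For compact $N\subset M$, the subgroup $G^0_N$ of elements of $G^0$ supported in $N$ is uniformly closed, and hence is a Polish group. This follows from local contractibility of measure-preserving homeomorphism groups and continuity of mass flow [F]; see [Y] for noncompact $M$.

**(c)** If $n\ne4$, every compactly supported volume-preserving homeomorphism of a round ball $B\subset\mathbb R^n$ is a uniform limit of compactly supported volume-preserving diffeomorphisms of $B$. This combines work of Munkres, Connell, Bing, Oh, Sikorav and Müller; see [Mü].

The approximants $g$ in (c) can be taken in $H(B,\mu)$. Indeed, centre $B$ at $0$ and put $g_\lambda(x)=\lambda g(x/\lambda)$. Then $g_\lambda^{-1}g\in H(B,\mu)$, and it converges uniformly to $g$ as $\lambda\to0$.

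We first show that $\|\cdot\|_a$ is bounded near the identity of $G^0_N$. Choose countably many closed balls $E_i$ whose interiors cover $M$, each lying in a ball of measure at most $a$. By (a), the group $G^0_N$ is covered by the countably many analytic sets
$$A=G^0_N\cap G^0_{E_{i_1}}\cdots G^0_{E_{i_k}}.$$
One of them is non-meagre. By Pettis's theorem [Ke, Theorem 9.9], $A^{-1}A$ then contains a neighbourhood of the identity. On this neighbourhood, $\|\cdot\|_a$ is bounded by a constant $c=c(N,a)$.

Now let $f\in G^0$. By (a), it is a product of elements supported in round balls of volume-preserving charts. Let $N$ be a compact set containing these balls in its interior, with $N=M$ if $M$ is closed. The same $N$ serves for all powers of $f$.

By (c), there is $g\in G^\infty\cap H(\operatorname{int}N,\mu)$ with $\|fg^{-1}\|_a\le c$. Proposition 3 and (2) give $S(g)\le S(f)+ac+4\mu(N)$. Applying (1) to $g$, we obtain
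$$S(f)\le a\|f\|_a\le S(f)+2ac+4\mu(N)+C_n(a+\mu(N)).$$
The error depends only on $N$ and $a$. This proves the remaining assertions of Theorem A. ∎

## 7. The corollaries

**Example.** Let $T$ be a tube around an embedded loop representing $\gamma\in[\pi,\pi]$. Let $f\in H(T,\mu)$ have flux $t\in H_1(T;\mathbb R)=\mathbb R$. For a suitable section, the cocycle of $f$ takes values in $\langle\gamma\rangle$, so $\overline\Psi(f)=t\,\psi(\gamma)$. By Theorem A and Bavard duality,
$$\lim_{k\to\infty}\frac{\|f^k\|_a}{k}=\frac{2|t|\,\mathrm{scl}(\gamma)}a .$$

**Proof of Corollary B.** An essential quasimorphism is nonzero on some element of $[\pi,\pi]$ [Bav]. The example then gives stable unboundedness; this is the implication proved in [BK].

Conversely, suppose that every $\psi\in\mathcal Q$ is a homomorphism. Then $\Psi$ factors through the flux, so $S=0$ on $G$. Theorem A gives the vanishing of the stable norm and the stated upper bounds. The lower bound on the diameter holds because $G^\infty$ contains elements whose supports have measure arbitrarily close to $\mu(M)$. ∎

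**Proof of Corollary C.** Let $\varphi$ be such a quasimorphism, with defect $D$, and put $d=D/a$. By Theorem A,
$$|\varphi(g)|\le D\|g\|_a\le d\,S(g)+O(1).$$
Apply this to $g=f_1^{lk_1}\cdots f_j^{lk_j}$, divide by $l$, and let $l\to\infty$. Using (2), we obtain
$$\Big|\sum k_i\varphi(f_i)\Big|\le d\,\sup_{\psi\in\mathcal Q}\Big|\sum k_i\overline\Psi(f_i)\Big|\tag{7}$$
for all integers $k_i$. By homogeneity and continuity, (7) holds for all real $k_i$.

Adding a homomorphism to $\psi$ does not change $\overline\Psi$ on $G$. So we may restrict to the set $\mathcal Q_0$ of those $\psi\in\mathcal Q$ that vanish on fixed elements representing a basis of $H_1(\pi;\mathbb Q)$. This set is convex, symmetric, pointwise bounded and pointwise closed. Hence it is compact for pointwise convergence. By (2), each function $\psi\mapsto\overline\Psi(f)$ is a uniform limit of the continuous functions $\psi\mapsto\Psi(f^k)/k$, so it is continuous.

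By (7) and separation of convex sets in $\mathbb R^j$, some $\psi\in\mathcal Q_0$ satisfies $\varphi(f_i)=d\,\overline\Psi(f_i)$ for $i=1,\dots,j$. By compactness, a single $\psi$ works for all $f\in G$. ∎
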